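\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gcl}{gcl}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\lwid}{lwid}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Bad}{Bad}
\newcommand{\Sd}{S_{\mathrm{def}}}
\newcommand{\Si}{S_{\mathrm{iso}}}
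\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}

\title{Conjugacy width in higher rank arithmetic spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be a nondegenerate quadratic form in $n\geq 5$ variables over a number field. We prove that the $S$-arithmetic subgroups of $\Spin_q$ have finite conjugacy width whenever the $S$-rank is at least two, with the bound conjectured by Avni and Meiri. They proved this under the Generalized Riemann Hypothesis, for $n\geq 17$, and with restrictions on $S$ and $q$. Our proof is unconditional.

More generally, we prove a local-to-global principle for the width of every conjugation-invariant subset. The main new tool is an analogue of the Mennicke symbol for rotations of a plane.
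\end{abstract}

\section{Introduction}

\subsection{Main results}

The width $\wid_\Gamma(X)$ of a subset $X$ of a group $\Gamma$ is the least $k\geq1$ for which $(X\cup X^{-1}\cup\{1\})^k$ is a subgroup, or $\infty$ if no $k$ works. Following Avni and Meiri \cite{AM23}, we write $\gcl_\Gamma(\gamma)$ for the set consisting of $1$ and the conjugates of $\gamma^{\pm1}$. The group $\Gamma$ has \emph{finite conjugacy width} if all these sets have finite width. For $S$-arithmetic groups, the following is known.
\begin{itemize}
\item In rank one, the set of commutators has infinite width \cite{BBF19}.
\item Arithmetic Chevalley groups of rank at least two are boundedly generated \cite{CK83,Tav90}. This is the source of the known bounds for their conjugacy classes and words; see \cite{Mor07,AM19,Gvo24}. Erovenko and Rapinchuk \cite{ER06} proved bounded generation for many isotropic orthogonal groups.
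\item Infinite anisotropic semisimple $S$-arithmetic groups are not boundedly generated \cite{CRRZ22}.
\item Avni and Meiri \cite[Conjecture 1.1.2]{AM23} conjectured that, in higher rank, the width of a conjugacy class is controlled by its widths at the compact archimedean places. Assuming the Generalized Riemann Hypothesis (GRH), they proved this for spin groups of anisotropic forms in $n\geq17$ variables, in two cases \cite[Theorem 1.1.1]{AM23}. In the first, $S$ contains a nonarchimedean place. In the second, the form splits over the $S$-adeles, the congruence kernel is trivial, and the Witt index is at least two at some place of $S$.
\end{itemize}

We prove their conjecture for the spin groups of all quadratic forms in at least five variables over number fields.

\begin{theorem}\label{thm:main}
Let $K$ be a number field and $S$ a finite set of places containing the archimedean ones. Let $q$ be a nondegenerate quadratic form over $K$ in $n\geq5$ variables, and suppose that $G=\Spin_q$ has $S$-rank at least two. Then every $S$-arithmetic subgroup $\Gamma\subseteq G(K)$ has finite conjugacy width. Moreover, there is $C=C(\Gamma)$ such that, for all $\gamma\in\Gamma$,
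\[
\wid_\Gamma(\gcl_\Gamma(\gamma))\leq C\cdot\max\left\{\wid_{G(K_v)}\big(\gcl_{G(K_v)}(\gamma)\big)\mid v\in\Sd\right\}.
\]
Here $\Sd$ is the set of real places where $q$ is definite, and an empty maximum is $1$.
\end{theorem}

This is a special case of a statement about arbitrary normal subsets. A subset $X\subseteq\Gamma$ has a compact closure in $G(\mathbf A)$, where $\mathbf A$ is the ring of $S$-adeles, and a compact closure in $G(K_v)$ for each $v\in\Sd$. Let $\lwid(X)$ be the largest of the widths of these closures.

\begin{theorem}\label{thm:local.global}
Let $K,S,q$ be as in Theorem \ref{thm:main}. There is $C=C(K,S,q)$ such that, for every $S$-arithmetic subgroup $\Gamma\subseteq G(K)$ and every conjugation-invariant subset $X\subseteq\Gamma$,
\[
\lwid(X)\leq\wid_\Gamma(X)\leq C\cdot\lwid(X).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item By the left inequality, the bound in Theorem \ref{thm:main} is optimal up to the constant.
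\item The rank hypothesis is necessary. A finitely generated group of finite conjugacy width has finite commutator width, and this fails in rank one by \cite{BBF19}.
\item We do not prove the conjecture of \cite{AM23} for other groups or over function fields. By \cite[Remark 1.1.4]{AM23}, it implies Serre's conjecture on the congruence subgroup property. The latter is open already for norm one groups of quaternion algebras (see \cite{Rap26}), and these are the groups that occur for $n=3,4$. The range $n\geq5$ is the one in which the congruence subgroup property of spin groups is known in general, by Kneser \cite{Kne79}, Rapinchuk \cite{Rap88} and Tomanov \cite{Tom89}.
\end{enumerate}
\end{remark}

\subsection{Applications}

\subsubsection{Verbal width}

For a word $w$, let $w(\Gamma)$ be the set of its values in $\Gamma$. The following was obtained in \cite[Corollary 1.2.2]{AM23} under GRH, for the groups treated there.

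\begin{corollary}\label{cor:words}
Let $\Gamma$ be as in Theorem \ref{thm:main}. Every word has finite width in $\Gamma$, and there is $C=C(\Gamma)$ such that, for every word $w$,
\[
\wid_\Gamma(w(\Gamma))\leq C\cdot\max\left\{\wid_{G(K_v)}\big(w(G(K_v))\big)\mid v\in\Sd\right\}.
\]
\end{corollary}

\subsubsection{Bounded lattices}

A group is \emph{bounded} if all its conjugation-invariant norms are bounded. Boundedness of cocompact lattices is recorded as an open problem in \cite{KLM}.

\begin{corollary}\label{cor:lattices}
Let $r,s\geq2$ with $r+s$ odd. Every lattice in $\SO(r,s)$, cocompact or not, is bounded and has finite commutator width.
\end{corollary}

The applications to model theory and to stability in \cite[\S1.2]{AM23} use GRH only through the main theorem of that paper, so they too become unconditional.

\subsection{Sketch of the proof}

As in \cite{AM23}, and earlier in the work of Carter, Keller and Paige \cite{Mor07}, we pass to an ultrapower. There a bound on width becomes a congruence subgroup property: a normal subgroup $N$ which is not too close to the center should contain a finite index subgroup of a principal congruence subgroup $G[I]$.

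In \S\ref{sec:central} we show that $D=G[I]/(N\cap G[I])$ is abelian for suitable $I$. The method is that of \cite{Kne79,Rap88,Tom89}: strong approximation on quadrics shows that $N$ has open orbits on spheres, so reflections act trivially on $D$. A bounded form of Kneser's theorem on orbits was proved in \cite{AM22} for $n\geq7$, when some place has Witt index at least two. We need it for $n\geq5$ and for every $S$ of higher rank.

It remains to show that $D$ is finite. Avni and Meiri do this by computing Steinberg symbols in a split adelic group, with the help of a form of Artin's primitive root conjecture. Our route in \S\ref{sec:symbols} is different. We show that $D$ is generated by the images of rotations of planes. Suppose that the plane of a rotation $u$ contains a vector $c$ whose norm is essentially a prime $Q$. Then the image of $u$ in $D$ depends only on $c$ and on the behavior of $u$ at $Q$, just as a Mennicke symbol \cite{BMS67} depends on one matrix entry modulo another.

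A binary form represents many primes, and we use this freedom twice. Two different primes represented by one plane bound the exponent of $D$. This is modeled on an argument of Carter and Keller \cite{CK83}, and it replaces GRH. One prime represented by two different planes bounds the number of generators of $D$.

\section{Notations}\label{sec:notations}

Throughout, $K,S,q,G$ are as in Theorem \ref{thm:main}, and $V$ is the underlying quadratic space.
\begin{itemize}
\item $O$ is the ring of $S$-integers. Ideals and primes are nonzero ideals and primes of $O$. The full adele ring is $\mathbb A$, and $\mathbf A$ is the restricted product of the fields $K_P$ over all primes $P$. A subscript $v$ or $P$ denotes a completion.
\item $(x|y)$ is the bilinear form with $(x|x)=q(x)$. Angle brackets around vectors denote their span. Around scalars, they denote a diagonal form.
\item $\Si=S\smallsetminus\Sd$. Since $n\geq5$, $V$ is isotropic at every place of $\Si$. For $S'\subseteq S$, put $G_{S'}=\prod_{v\in S'}G(K_v)$.
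\item We fix $v_0,v_1\in\Si$ such that either $v_0\neq v_1$, or $v_0=v_1$ and $V_{v_0}$ has Witt index at least two.
\item Using weak approximation, we fix an orthogonal basis $e_1,\dots,e_n$ with $q(e_i)\in O$ such that $\langle e_3,e_4\rangle$ is isotropic at every place of $\Si$. If $v_0=v_1$, we also require $\langle e_1,e_2\rangle$ to be isotropic at $v_0$.
\item $V^{(k)}=\langle e_1,\dots,e_k\rangle$ and $G^{(k)}=\Spin(V^{(k)})$. For $k\geq5$, the space $V^{(k)}$ satisfies our assumptions with the same $\Sd,v_0,v_1$.
\item $M=\bigoplus Oe_i$, and $\cC$ is the $O$-order generated by $M$ in the Clifford algebra. We view $G$ inside the Clifford algebra. Juxtaposition is Clifford multiplication, the action on vectors is $g(x)=gxg^{-1}$, and $[g,h]=ghg^{-1}h^{-1}$. The stabilizer of a vector $a$ is $G_a$, and the reflection in $a$ is $\tau_a$.
\item For an ideal $I$, put $G[I]=G(K)\cap(1+I\cC)$, $\Omega_P[I]=G(K_P)\cap(1+I\cC_P)$ and $\Omega[I]=\prod_P\Omega_P[I]$. Also $G(O)=G[O]$ and $G(O_P)=\Omega_P[O]$.
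\item $\Sigma$ is a finite set of primes which generates the class group of $O$. It contains the primes dividing $\prod q(e_i)$ and all primes of residue characteristic at most $p_0$. Here $p_0\geq11$ is sufficiently large in terms of $n$ and $[K:\mathbb Q]$.
\end{itemize}

We use the following classical facts; see \cite[\S\S91, 92, 101, 104]{OMe} and \cite[Theorem 7.12]{PR94}. In the first two, $W$ is a nondegenerate quadratic space over $K$ of dimension at least three.
\begin{enumerate}[(F1)]
\item The spinor norms of $\SO(W)(K)$ are the elements of $K^\times$ that are positive at the real places where $W$ is definite. The spinor norm of $\SO(W_v)$ is onto unless $W_v$ is real and definite.
\item If $W$ is isotropic at $v$, then $\Spin(W)(K)$ is dense in the adelic points of $\Spin(W)$ away from $v$.
\item Let $P\notin\Sigma$. A unimodular $O_P$-lattice of rank at least two represents every unit, and has a rotation whose spinor norm is a nonsquare unit. If its rank is at least three, it primitively represents every element of $O_P$. In a unimodular lattice of rank $k$, the orthogonal complement of a primitive vector contains a unimodular lattice of rank $k-2$.
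\item Let $P\notin\Sigma$. The spin group of a unimodular $O_P$-lattice of rank at least four is transitive on the primitive vectors of a given norm. Its first congruence subgroup is transitive on those which also have a given reduction. The group $G(O_P)$ is transitive on the pairs in $M_P$ with a given Gram matrix of unit determinant.
\end{enumerate}

If $\Pi$ is a nondegenerate plane, its even Clifford algebra $L$ is a quadratic \'etale algebra, and $\Pi$ is a free $L$-module of rank one. We have $q(zc)=\Nm(z)q(c)$ for $z\in L$ and $c\in\Pi$. The group $\Spin(\Pi)$ consists of the elements $y\in L$ of norm one, and $y(c)=y^2c$. If $W$ is ternary, every $z\in\Spin(W)$ with $\tr(z)\neq\pm2$ lies in $\Spin(\Pi)$ for a nondegenerate plane $\Pi\subseteq W$, and $L=K[\sqrt{\tr(z)^2-4}]$. Here $\tr$ is twice the scalar part.

\section{Approximation on quadrics}\label{sec:approx}

\subsection{Admissible vectors}

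\begin{definition}
Let $v\in S$. A vector $a\in V_v$ is \emph{admissible} if $q(a)\neq0$ and, in case $v\in\Si$, the space $a^\perp$ is isotropic. A vector of $V$ is admissible if it is so at every $v\in S$.
\end{definition}

By Witt's theorem, admissibility of $a\in V_v$ depends only on the square class of $q(a)$. By (F1), $G(K_v)$ is then transitive on the vectors of norm $q(a)$. Note that $e_1$ is admissible, and that $e_k$ is admissible in $V^{(k)}$ for $k\geq5$.

\begin{lemma}\label{lem:plane.admissible}
Every nondegenerate plane in $V_v$ ($v\in S$), or in $V$, contains an admissible vector.
\end{lemma}

\begin{proof}
By weak approximation it suffices to treat $v\in\Si$. Write $V_v=\mathbb H\perp B$, with $\mathbb H$ a hyperbolic plane. Then $a^\perp\cong\langle-q(a)\rangle\perp B$, so $a$ is admissible if $B$ represents $q(a)$. If $v$ is nonarchimedean, $B$ misses at most one square class, while a plane represents at least two. If $v$ is real and $B$ misses a sign, then no plane of $V_v$ is definite of that sign. The complex case is trivial.
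\end{proof}

\begin{lemma}\label{lem:product.admissible}
There is $C$ such that every $g\in G(K)$ is, up to a scalar, a product of at most $C$ admissible vectors.
\end{lemma}

\begin{proof}
Suppose first that $g$ lies in a small fixed neighborhood $\mathcal N$ of $1$ in $G_{\Si}$. Let $g_1$ be its image in $\SO(V)$, and put $a_i=g_i(e_i)+e_i$ and $g_{i+1}=\tau_{e_i}\tau_{a_i}g_i$. Then $g_{i+1}$ fixes $e_1,\dots,e_i$, and $a_i$ is close to $2e_i$ at $\Si$. Thus $g$ is proportional to $a_1e_1\cdots a_ne_n$.

It is therefore enough to treat a product $ab$ with $q(a)q(b)$ a nonzero square at every place of $\Si$. Inserting $b'b'$ for a generic $b'$ close to $b$, we may assume that $\langle a,b\rangle$ is a nondegenerate plane. Choose an admissible $c$ in it. The vector $c'=abc$ has norm $q(a)q(b)q(c)$, so it is admissible, and $ab$ is proportional to $c'c$.

By Lemma \ref{lem:local.S}, every element of $G_{\Si}$ is a product of a bounded number of conjugates of elements of $\mathcal N$. By weak approximation, every $g\in G(K)$ is a product of a bounded number of $G(K)$-conjugates of elements of $G(K)\cap\mathcal N$. Conjugation preserves admissibility.
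\end{proof}

\subsection{Strong approximation}

The next two lemmas are standard consequences of (F1) and (F2). We include their proofs.

\begin{lemma}\label{lem:transport}
Let $\mathbf a$ be a tuple in $V$ spanning a nondegenerate subspace $A$. Suppose that $A^\perp$ has dimension at least three and is isotropic at some place of $S$. Let $\mathbf b$ be a tuple in $V$ with $\mathbf b=g(\mathbf a)$ for some $g\in G(\mathbb A)$. Then there are $g'\in G(K)$ with $g'(\mathbf a)=\mathbf b$ which are arbitrarily close to $g$ in $G(\mathbf A)$.
\end{lemma}

\begin{proof}
By Witt's theorem, $\mathbf b=g_0(\mathbf a)$ with $g_0\in\SO(V)(K)$. At a real place where $A^\perp$ is definite, $g_v^{-1}g_0\in\SO(A^\perp_v)$, so $g_0$ has positive spinor norm. By (F1) we may modify $g_0$ by an element of $\SO(A^\perp)(K)$ so that it lifts to $G(K)$. Now apply (F2) to $g_0^{-1}g\in\Spin(A^\perp)(\mathbb A)$.
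\end{proof}

\begin{lemma}\label{lem:quadric}
Let $W$ be a nondegenerate space over $K$ of dimension at least three, let $r\in K^\times$, and let $Y=\{y\in W\mid q(y)=r\}$. Let $\cY=\prod_v\cY_v$ be a nonempty open subset of $Y(\mathbb A)$. Assume the following.
\begin{enumerate}
\item $W$ is isotropic at $v_1$, and $\cY_{v_1}$ is invariant under $\Spin(W_{v_1})$.
\item For some prime $Q\notin\Sigma$, $\val_Q(r\det W)$ is odd, and $\cY_Q$ is invariant under an element of $\SO(W_Q)$ whose spinor norm is a nonsquare unit.
\end{enumerate}
Then $\cY$ contains a point of $Y(K)$.
\end{lemma}

\begin{proof}
By Hasse--Minkowski there is $y_0\in Y(K)$, and every point of $\cY$ is $g(y_0)$ for some $g\in\SO(W)(\mathbb A)$. Let $H=\SO(y_0^\perp)$ and let $\theta$ be the spinor norm. If $\dim W\geq4$, then $K^\times\theta(H(\mathbb A))=\mathbb A^\times$. If $\dim W=3$, then $\theta(H(\mathbb A))$ is the group of idelic norms from $K(\sqrt{-r\det W})$. This field is ramified at $Q$. So $K^\times\theta(H(\mathbb A))$ has index two and does not contain a nonsquare unit placed at $Q$.

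In both cases we can choose $g$ with $g(y_0)\in\cY$ and $\theta(g)\in K^\times$. By (F1), $\theta(g)=\theta(g_0)$ for some $g_0\in\SO(W)(K)$. Then $g_0^{-1}g$ lifts to $\Spin(W)(\mathbb A)$. Approximate the lift away from $v_1$ by a rational element $g_1$. The point $g_0g_1(y_0)$ lies in $\cY$.
\end{proof}

\begin{lemma}\label{lem:big}
Let $H$ be a connected $K$-group and $\phi$ a nonconstant regular function on $H$. Let $U$ be a nonempty open set of adelic points of $H$ away from $v_0$, and suppose that $\phi(H(K)\cap U)\subseteq O$. For every $R$ there is a nonempty open $U'\subseteq U$ such that $|\phi|_{v_0}>R$ on $H(K)\cap U'$.
\end{lemma}

\begin{proof}
We may assume that $U$ is relatively compact. Then $\phi$ takes only finitely many values with $|\phi|_{v_0}\leq R$ on $H(K)\cap U$. At any one prime, the preimage of these values is closed and nowhere dense. Remove it.
\end{proof}

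\section{Normal subgroups in the ultrapower}\label{sec:central}

\subsection{Large subgroups}

In this section and the next, we work in an ultrapower over a non-principal ultrafilter on $\mathbb N$. We write $K^*$, $V^*$ and $\mathbb Z^*$, but omit the star elsewhere. Ideals, primes, completions, adeles, open sets, arithmetic subgroups, field extensions and finite sets of places are all internal, that is, ultraproducts of ordinary ones. The set $S\cup\Sigma$ does not change. A set is dense if it meets every nonempty internal open set. By \L o\'s's theorem, the results of \S\S\ref{sec:notations}--\ref{sec:approx} and of the appendix hold for these objects with the same constants. So do class field theory and Chebotarev's theorem.

The subgroups called $N$ below are usually not internal. They are closed only under \emph{bounded} products, meaning products whose length is an ordinary natural number. Finiteness of their indices and quotients is meant in the ordinary sense.

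\begin{definition}
An element of $G(K^*)$ is \emph{separated} if it is noncentral and, for each $v\in\Sd$, its distance from the center of $G(K_v)$ is not infinitesimal.
\end{definition}

The goal of \S\S\ref{sec:central}--\ref{sec:symbols} is the following theorem. It contains the case $G=\Spin_q$ of \cite[Conjecture 1.3.1]{AM23}.

\begin{theorem}\label{thm:ultra}
Let $N\subseteq G(K^*)$ be a subgroup which contains a separated element and is normalized by an internal $S$-arithmetic subgroup. Then $N\cap G[J]$ has finite index in $G[J]$ for some ideal $J$.
\end{theorem}

\begin{lemma}\label{lem:dense}
Let $N,N'$ be subgroups which contain separated elements and are normalized by an internal $S$-arithmetic subgroup $\Delta$.
\begin{enumerate}
\item There is an ideal $J$ such that, for $v\in\{v_0,v_1\}$, the group $N\cap\Delta$ meets every nonempty open subset of $\Omega[J]\times G_{S\smallsetminus\{v\}}$.
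\item $N\cap N'$ contains a separated element.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma\in N$ be separated and put $\Delta'=\Delta\cap\gamma^{-1}\Delta\gamma$. The set $B_{\Delta'}(\gamma)$, defined in the appendix, lies in $N\cap\Delta$. By (F2), the closure of $\Delta'$ contains $\Omega[I]\times G_{S\smallsetminus\{v\}}$ for some $I$; the groups $G(K_w)$, $w\in S$, have no proper open subgroups of finite index. At all but finitely many primes, $\gamma$ is integral with noncentral reduction. So the first claim follows from Lemmas \ref{lem:local.open}, \ref{lem:local.S} and \ref{lem:local.P}(1).

For the second, fix two standard elements of $G_{\Sd}$ whose commutator is noncentral in every factor. Choose $\gamma\in N\cap\Delta$ and $\gamma'\in N'\cap\Delta$ close to them. By an open condition at one prime, we can also make $[\gamma,\gamma']$ noncentral. This commutator is separated and lies in $N\cap N'$.
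\end{proof}

\begin{definition}
A subgroup $N\subseteq G(K^*)$ is \emph{large} if it contains a separated element and is normalized by some $G[I]$. Put $N[I]=N\cap G[I]$. An ideal $I$ is a \emph{level} of $N$ if $G[I]$ normalizes $N$ and $N[I]$ is dense in $\Omega[I]\times G_{S\smallsetminus\{v\}}$ for $v\in\{v_0,v_1\}$.
\end{definition}

By Lemma \ref{lem:dense}, every sufficiently small ideal is a level of a large subgroup, and the intersection of two large subgroups is large.

\subsection{Orbits on spheres}

\begin{proposition}\label{prop:orbit}
If $N$ is large, $I$ is a level of $N$, and $a\in V^*$ is admissible, then $G[I]$ and $N[I]$ have the same orbit through $a$.
\end{proposition}

\begin{proof}
We may assume that $N=N[I]$ and $a\in M$. Put $\alpha=q(a)$.

\medskip\noindent\textbf{Step 1: Linked pairs.}
There is $h\in N$ such that $c_0=h(a)$ and $t=(a|c_0)$ satisfy: $t^2\neq\alpha^2$, and $\langle a,c_0\rangle^\perp$ is isotropic at $v_0$. Indeed, if $v_0=v_1$, Lemma \ref{lem:big} lets us make $|t|_{v_0}$ so large that $\langle a,c_0\rangle$ is hyperbolic at $v_0$. If $v_0\neq v_1$, then $N$ is dense in $G(K_{v_0})$. The conditions are open, and they hold for a generic element fixing pointwise a hyperbolic plane of $a^\perp$.

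Call a pair $(x,y)$ \emph{linked} if it lies in the $G[I]$-orbit of $(a,c_0)$. Then $y\in N(x)$, because $N$ is normal in $G[I]$. Call it \emph{linked at $v$} if it lies in the orbit under $\Omega_v[I]$, for a prime $v$, or under $G(K_v)$, for $v\in S$. These local orbits are open among the pairs with the Gram matrix of $(a,c_0)$. By Lemma \ref{lem:transport}, a pair in $V^*$ which is linked at all places is linked.

Let $\mathcal B$ consist of $\Sigma$ and the primes dividing $I\alpha(\alpha^2-t^2)$. For $P\notin\mathcal B$, every pair in $M_P$ with the right Gram matrix is linked at $P$, by (F4). At $v_0$, every pair with the right Gram matrix is linked, by (F1). Fix a prime $Q_0\notin\mathcal B$, and put
\[
\cV=(S\smallsetminus\{v_0\})\cup\mathcal B\cup\{Q_0\}.
\]

\medskip\noindent\textbf{Step 2: Local conditions.}
Let $q(b)=\alpha$ and $s=(a|b)\neq\pm\alpha$. The solutions of
\begin{equation}\label{eq:common}
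q(c)=\alpha,\qquad (a|c)=(b|c)=t
\end{equation}
are the vectors $c=\frac{t}{\alpha+s}(a+b)+y$, where
\[
y\in W_b:=\langle a,b\rangle^\perp,\qquad q(y)=r_b:=\alpha-\frac{2t^2}{\alpha+s}.
\]
For each $v\in\cV$ we construct a nonempty open subset $Y_v$ of the local orbit of $a$ such that every $b\in Y_v$ has the following properties.
\begin{enumerate}[(a)]
\item $s\neq\pm\alpha$ and $r_b\neq0$. There is $c\in V_v$ such that $(a,c)$ and $(b,c)$ are linked at $v$.
\item If $v=v_1$, then $W_b$ is isotropic.
\item If $v=Q_0$, then $\val_v(r_b\det W_b)$ is odd and $W_b\cap M_v$ contains a unimodular plane.
\end{enumerate}

Choose $\delta\in\langle a,c_0\rangle_v^\perp$ with $q(\delta)\neq0$. At $Q_0$, take $\delta$ primitive with $\val(q(\delta))=1$. If $v=v_1$, the projection of $c_0$ to the isotropic space $a^\perp$ lies in a hyperbolic plane of $a^\perp$, and we take $\delta$ orthogonal to that plane.

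Put $a'=a-(t/\alpha)c_0$ and $g_\epsilon=\exp(\epsilon a'\delta)$. This element fixes $c_0$, and $b_\epsilon=g_\epsilon(a)=a-2\epsilon q(a')\delta+O(\epsilon^2)$. As $\epsilon\to0$, the plane $\langle a,b_\epsilon\rangle$ tends to $\langle a,\delta\rangle$, and $r_{b_\epsilon}$ tends to $\alpha-t^2/\alpha\neq0$. So (a)--(c) hold for $b_\epsilon$, with $c=c_0$, when $\epsilon\neq0$ is small. They persist for $b$ close to $b_\epsilon$, since \eqref{eq:common} is then a smooth family of quadrics.

\medskip\noindent\textbf{Step 3: A criterion.}
We claim that a vector $b\in G[I](a)$ lies in $N(a)$ if the following hold:
\begin{enumerate}[(i)]
\item $b\in Y_v$ for all $v\in\cV$;
\item $b\not\equiv-a\pmod P$ for all primes $P\notin\cV$;
\item $|s|_{v_0}$ is so large that $s^2-\alpha^2$ and $r_b/\alpha$ are squares at $v_0$.
\end{enumerate}
Let $\cY_v$ be the set of local solutions $y$ for which $(a,c)$ and $(b,c)$ are linked at $v$. For $v\in\cV$ it is nonempty by (a).

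At $v_0$ we have $a^\perp\cong\langle-\alpha\rangle\perp W_b$. This space is isotropic, so $W_b$ represents $\alpha$, and hence $r_b$. Thus $\cY_{v_0}\neq\emptyset$. If $v_0=v_1$, then $W_b$ is isotropic at $v_0$, because $\langle a,b\rangle$ is hyperbolic there.

Let $P\notin\cV$ be a prime with uniformizer $\pi$. We need an integral solution of \eqref{eq:common}. The lattice $M'=a^\perp\cap M_P$ is unimodular of rank at least four. Write $b=(s/\alpha)a+\pi^jb'$ with $b'\in M'$ primitive, and look for $c=(t/\alpha)a+c'$ with $c'\in M'$. The equations become
\[
q(c')=\rho:=(\alpha^2-t^2)/\alpha,\qquad (b'|c')=\kappa:=\pi^{-j}t(\alpha-s)/\alpha.
\]
Here $\rho$ is a unit. If $j>0$, then $b\equiv a$ by (ii), so $\alpha+s$ is a unit and $\pi^{2j}$ divides $\alpha-s$. Hence $\kappa\in O_P$ in all cases. By (F3), choose $c''\in M'$ of norm $\rho$, and then a primitive $y'\in M'$ orthogonal to $c''$ of norm $q(b')-\kappa^2/\rho$. By (F4), an isometry of $M'$ carries $(\kappa/\rho)c''+y'$ to $b'$. It carries $c''$ to a solution $c'$.

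Now Lemma \ref{lem:quadric} applies. Its first hypothesis holds because $\Spin(W_b)$ fixes $a$ and $b$. Its second holds at $Q_0$ by (c) and (F3), since $\cY_{Q_0}$ is defined by the integrality of $c$. We obtain $c\in V^*$ with $(a,c)$ and $(b,c)$ linked. Thus $b\in N(a)$.

\medskip\noindent\textbf{Step 4: Reduction to the criterion.}
Let $g\in G[I]$. By density, there is $g_1\in Ng$ with $g_1(c_0)\in Y_v$ for all $v\in\cV$. We may also require that $a_1=g_1^{-1}(a)$ satisfies $a_1\neq\pm a$ and $(a_1|a)\neq-t$. For $x\in G_a\cap G[I]$, put $b=g_1x(c_0)$. Since $b=g_1xhx^{-1}(a)$, it lies in $Ng(a)$. So it suffices to choose $x$ such that $b$ satisfies (i)--(iii).

Condition (i) holds if $x$ is close to $1$ at $\cV$. If (ii) fails at $P$, then $x(c_0)\equiv-a_1$, so $P$ divides $t+(a_1|a)$. There are only finitely many such $P$. At each of them outside $\cV$, the orbit of $c_0$ modulo $P$ under $G_a(O_P)$ has more than one point, by (F4). So (i) and (ii) hold for $x$ in a nonempty open set of adelic points of $G_a$ away from $v_0$. The function $x\mapsto(a|b)=(a_1|x(c_0))$ is nonconstant, because $a_1\neq\pm a$. By Lemma \ref{lem:big} we can shrink the open set to ensure (iii). Since $a$ is admissible, (F2) provides a rational $x$ in it.
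\end{proof}

\subsection{Centrality}

\begin{proposition}\label{prop:central}
Let $N$ be large.
\begin{enumerate}
\item If $g$ is an admissible vector or $g\in G(K^*)$, there is an ideal $J$ such that $[g,x]\in N$ for all $x\in G[J]$.
\item If $I$ is a level of $N$, then $G[I]/N[I]$ is abelian.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a$ be admissible. The group $N'=N\cap a^{-1}Na$ is large; let $J$ be a level of it. By Proposition \ref{prop:orbit}, every $x\in G[J]$ can be written as $x=\nu y$ with $\nu\in N'$ and $y\in G_a$. As $y$ commutes with $a$, we get $[a,x]=a\nu a^{-1}\nu^{-1}\in N$. The first claim now follows from Lemma \ref{lem:product.admissible} and the identity $[g_1g_2,x]=[g_1,g_2xg_2^{-1}][g_2,x]$.

Let $g\in G[I]$, and take $J\subseteq I$ as in the first claim. By density, $G[I]=N[I]G[J]$. So $g$ is central modulo $N[I]$.
\end{proof}

\section{Symbols of plane rotations}\label{sec:symbols}

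Fix a large subgroup $N$ and a level $I$ of $N$ which is divisible by all primes of $\Sigma$. Let
\[
\chi:G[I]\to D:=G[I]/N[I]
\]
be the projection. The group $D$ is abelian, and $\chi(G[J])=D$ for every $J\subseteq I$. We will prove that $D$ is finite.

\subsection{The characters $\psi_g$}

Let $g$ be an admissible vector or an element of $G(K^*)$. Put $\Omega_g=\Omega[I]\cap g^{-1}\Omega[I]g=\prod_P\Omega_{g,P}$. The formula
\[
\psi_g(x)=\chi(x)\,\chi(gxg^{-1})^{-1}
\]
defines a homomorphism $G(K^*)\cap\Omega_g\to D$. By Proposition \ref{prop:central}, it is trivial on some $G[J]$. By (F2), it extends uniquely to a homomorphism $\psi_g:\Omega_g\to D$ which is trivial on an open subgroup.

We need to control this open subgroup uniformly in $g$. Put $W_0=\langle e_1,e_3,e_4\rangle$, and define sets $\cK_P\subseteq V_P$ and $\cL_P\subseteq G(K_P)$ as follows.
\begin{itemize}
\item For $P\notin\Sigma$, let $\cK_P$ be the set of vectors of $M_P$ of unit norm, and let $\cL_P=G(O_P)$.
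\item For $P\in\Sigma$, let $\cK_P$ be a compact open set of anisotropic vectors which contains $e_1$ and meets every plane in $W_0\otimes K_P$. It exists because the Grassmannian is compact and no such plane is totally isotropic. It also meets every plane in any ternary subspace sufficiently close to $W_0\otimes K_P$.

Let $\cL_P$ be a compact open set such that any two vectors of $K_P^\times\cK_P$ of equal norm are related by an element of $\cL_P$. It exists by (F1) and compactness.
\end{itemize}
By Lemmas \ref{lem:local.open} and \ref{lem:local.P}(1), there is an ideal $I_1\subseteq I$, with the same prime divisors as $I$, which has the following property. For every $P$ and every $g\in\cK_P\cup\cL_P$, each element of $\Omega_P[I_1]$ is a product of at most $C$ commutators in $\Omega_P[I]\cap g^{-1}\Omega_P[I]g$. Here $C$ is an ordinary natural number independent of $P$. Since $D$ is abelian, we obtain:

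\begin{lemma}\label{lem:uniform}
Let $\mathcal Q$ be an internal set of primes. If $g\in K_P^\times\cK_P\cup\cL_P$ for all $P\in\mathcal Q$, then $\psi_g$ is trivial on $\prod_{P\in\mathcal Q}\Omega_P[I_1]$.
\end{lemma}

Put $I_2=8I_1$.

\begin{definition}
Let $Q\nmid I$ be a prime. An admissible vector $c\in V^*$ is \emph{$Q$-adapted} if $c\in K_P^\times\cK_P$ for all $P\neq Q$, and some $K_Q^\times$-multiple of $c$ lies in $M_Q$ and has norm of valuation one. In this case, put $D_c=\psi_c(\Omega_{c,Q})$.
\end{definition}

\begin{lemma}\label{lem:symbol}
Let $c$ be $Q$-adapted, let $\Pi$ be a nondegenerate plane containing $c$, and let $u\in\Spin(\Pi)\cap G[I_2]$. There is $x_Q\in G(O_Q)$ with $x_Q(c)=uc$. Every such $x_Q$ lies in $\Omega_{c,Q}$ and satisfies $\chi(u)=\psi_c(x_Q)$. In particular, $\chi(u)\in D_c$.
\end{lemma}

\begin{proof}
The vector $uc$ has the same norm as $c$. We construct $x\in G(\mathbb A)$ with $x(c)=uc$. At $v\in S$ we use admissibility. At $P\nmid I$, multiplication by $u$ preserves the primitive vectors of $\Pi_P\cap M_P$, so (F4) gives $x_P\in G(O_P)$. At $P\mid I$, the binomial series gives a square root $x_P\in\Spin(\Pi_P)\cap\Omega_P[I_1]$ of $u$, and $x_P(c)=x_P^2c=uc$.

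The equation $x(c)=uc$ is equivalent to $cxc^{-1}=u^{-1}x$. So the component of $x$ in $G(\mathbf A)$ lies in $\Omega_c$. By Lemma \ref{lem:transport}, we can approximate it by $x'\in G(K^*)$ satisfying the same equation. Then
\[
\chi(u)=\chi(x')\chi(u^{-1}x')^{-1}=\psi_c(x')=\psi_c(x)=\psi_c(x_Q),
\]
where the last equality is Lemma \ref{lem:uniform}.
\end{proof}

\begin{lemma}\label{lem:same.group}
If $c_1,c_2$ are $Q$-adapted and $q(c_1)=q(c_2)$, then $D_{c_1}=D_{c_2}$.
\end{lemma}

\begin{proof}
By (F4), the choice of the $\cL_P$, and Lemma \ref{lem:transport}, there is $g\in G(K^*)$ with $g(c_1)=c_2$ and $g\in\cL_P$ for all $P$. By Lemma \ref{lem:uniform}, $\chi(gxg^{-1})=\chi(x)$ for all $x\in G[I_1]$. Hence $\psi_{c_2}(gxg^{-1})=\psi_{c_1}(x)$ whenever both $x$ and $c_1xc_1^{-1}$ lie in $G[I_1]$. Every element of $\Omega_{c_1,Q}$ is a limit of such $x$. So $D_{c_1}\subseteq D_{c_2}$, and the reverse inclusion follows by symmetry.
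\end{proof}

\begin{lemma}\label{lem:cyclic}
Suppose that $D^m=1$ for an ordinary natural number $m$, that $Q\nmid m$, and that $c$ is $Q$-adapted. Then $D_c$ is cyclic.
\end{lemma}

\begin{proof}
Scale $c$ at $Q$ so that it is integral and its norm has valuation one. An element $x\in G(O_Q)$ lies in $\Omega_{c,Q}$ if and only if $xcx^{-1}c^{-1}=x(c)c/q(c)$ is integral. This happens if and only if $x(c)\equiv\lambda(x)c\pmod Q$ for some scalar $\lambda(x)$. We get an internal homomorphism $\lambda:\Omega_{c,Q}\to(O/Q)^\times$. By (F4), its kernel is $\Omega_Q[Q]\cdot G_c(O_Q)$.

Every element of $\Omega_Q[Q]$ is an $m$th power in that group, so $\psi_c$ is trivial on it. By definition $\psi_c$ is trivial on the rational points of $G_c$ in $\Omega_c$, so by (F2) it is trivial on $G_c(O_Q)$. Thus $D_c$ is a quotient of an internally cyclic group modulo its $m$th powers, and this is cyclic.
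\end{proof}

\subsection{Generation by plane rotations}

Put $\beta=-q(e_1)q(e_3)q(e_4)$. For a nondegenerate plane $\Pi\subseteq V^*$, let $\Bad(\Pi)$ be the finite set of primes $P\nmid I$ at which $\Pi_P\cap M_P$ is not unimodular.

\begin{definition}
A nondegenerate plane $\Pi\subseteq V^*$ is \emph{neat} if:
\begin{enumerate}
\item $\Pi_P$ meets $\cK_P$ for every prime $P$;
\item $\Pi_P\cap M_P$ represents $\beta$ for every $P\mid I$ with $P\notin\Sigma$;
\item its even Clifford algebra is a field which is ramified at some prime not dividing $I$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:generation}
Let $\mathcal R$ be a finite set of primes not dividing $I$. Every $\eta\in D$ equals $\chi(u_1)\chi(u_2)$, where $u_i\in\Spin(\Pi_i)\cap G[I_2]$, the planes $\Pi_i$ are neat, and $\Bad(\Pi_i)\cap\mathcal R=\emptyset$.
\end{proposition}

\begin{proof}
Write $G^{(k)}[J]=G^{(k)}(K^*)\cap G[J]$.

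\medskip\noindent\textbf{Step 1: Reduction to four variables.}
We show, by descending induction on $k\geq4$, that $\chi(G^{(k)}[J])=D$ for all $J\subseteq I$. Suppose this holds for some $k\geq5$. The commutator subgroup of $G^{(k)}[J]$ is large in $G^{(k)}(K^*)$ and lies in $\ker\chi$. Let $J'\subseteq J$ be a level of it. Proposition \ref{prop:orbit}, applied to $e_k\in V^{(k)}$, gives $\chi(G^{(k-1)}[J'])=\chi(G^{(k)}[J'])=D$.

\medskip\noindent\textbf{Step 2: Reduction to three variables.}
Let $H=G^{(4)}$ and choose a prime $Q_0\nmid I$. Let $\cV$ consist of $S\smallsetminus\{v_0\}$, the primes dividing $I$, and $Q_0$. For $v\in S$, the group $H(K_v)$ is $\SU(2)^2$ or a product of groups $\SL_2$ over local fields, so it is perfect of finite commutator width. By (F2) and Lemma \ref{lem:local.open}, the commutator subgroup of $H[I_2]$ meets every nonempty open subset of some open subgroup $\Lambda\subseteq\prod_{v\in\cV}H(K_v)$, which contains the factors with $v\in S$. By Step 1, we can therefore write $\eta=\chi(u)$ with $u\in H[I_2]$ in any prescribed nonempty open subset of $\Lambda$.

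Put $f_v=e_2$ for $v\neq Q_0$. Let $f_{Q_0}$ be a primitive vector in $\langle e_2,e_3,e_4\rangle_{Q_0}$ whose norm has valuation one. Choose an invertible $X_v\in\mathfrak{so}(V^{(4)}_v)$ with $X_vf_v=e_1$. For small $\epsilon\neq0$,
\[
(1-\exp(\epsilon X_v))^{-1}e_1=-\epsilon^{-1}(f_v+O(\epsilon)).
\]
So we may assume that the linear map $1-u$ is invertible on $V^{(4)}$, and that the line through $w=(1-u)^{-1}(e_1)$ is as close as we wish to the line through $f_v$, for all $v\in\cV$. Put $W=w^\perp\cap V^{(4)}$. It is close to $W_0$ at all $v\in\cV\smallsetminus\{Q_0\}$. We can thus arrange the following.
\begin{enumerate}[(a)]
\item $W$ is nondegenerate and represents $q(e_1)$ at every $v\in S\smallsetminus\{v_0\}$. It is isotropic at $v_1$ if $v_1\neq v_0$.
\item For $P\mid I$, the space $W_P$ meets the orbit $\Omega_P[I_2](e_1)$.
\item $\val_{Q_0}(\det W)$ is odd.
\item For $P\in\Sigma$, every plane in $W_P$ meets $\cK_P$. For the other $P\mid I$, the lattice $W_P\cap M_P$ is unimodular of determinant $-\beta$ modulo squares.
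\end{enumerate}
At $v_0$, Witt cancellation gives $W\cong\langle-q(w),q(e_1),q(e_2)\rangle$. So $W$ represents $q(e_1)$ at $v_0$, and it is isotropic there if $v_0=v_1$. For $P\nmid I$, the lattice $W_P\cap M_P$ contains a unimodular plane by (F3), so it represents $q(e_1)$.

By Lemma \ref{lem:quadric}, there is $c\in W$ of norm $q(e_1)$ which is integral at all $P\nmid I$ and lies in $\Omega_P[I_2](e_1)$ for all $P\mid I$. By Lemma \ref{lem:transport}, $c=x(e_1)$ with $x\in G[I_2]$. Conjugation by $e_1$ preserves $\cC$, so $ce_1^{-1}=[x,e_1]$ lies in $H[I_2]$. By Lemma \ref{lem:uniform}, $\chi(ce_1^{-1})=\psi_{e_1}(x)=1$.

Since $e_1=w-u(w)$, the reflection $\tau_{e_1}$ sends $u(w)$ to $w$. Also $\tau_c$ fixes $w$. Therefore $u'=ce_1^{-1}u$ lies in $\Spin(W)\cap G[I_2]$, and $\chi(u')=\eta$.

\medskip\noindent\textbf{Step 3: Making the planes neat.}
We take $u_2=z$ and $u_1=u'z^{-1}$ for a suitable $z\in\Spin(W)\cap G[I_2]$. Enlarge $\mathcal R$ so that it contains all $P\nmid I$ at which $W_P\cap M_P$ is not unimodular.

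For $P\in\mathcal R$, we require that $\tr(z)$ and $\tr(u'z^{-1})$ are not congruent to $\pm2$ modulo $P$. This can be achieved in the spin group of a unimodular plane of $W_P\cap M_P$. Indeed, modulo $P$ that group is a conic with at least ten points. Both traces are linear functions on it, and the conditions exclude at most eight points.

Choose two primes $R_1,R_2\notin\mathcal R$ not dividing $I$. At $R_i$ the integral points of $\Spin(W)$ form $\SL_2(O_{R_i})$, and we require that $\val_{R_i}(\tr(u_i)^2-4)=1$. By (F2), there is $z$ satisfying all these conditions.

Let $\Pi_i\subseteq W$ be the plane of $u_i$. Its even Clifford algebra is ramified at $R_i$. For $P\in\mathcal R$, the bivector part of $u_i$ is integral and its square is a unit, so $\Pi_{i,P}\cap M_P$ is unimodular. For $P\in\Sigma$ we have (d).

At every other prime, $W_P\cap M_P$ is unimodular, and we claim that $\Pi_{i,P}\cap M_P$ represents minus its determinant. This is clear if $\Pi_{i,P}\cap M_P$ is unimodular. Otherwise, a primitive normal vector of $\Pi_i$ in $W_P\cap M_P$ is isotropic modulo $P$, so it lies in a hyperbolic sublattice of rank two. The orthogonal complement of that sublattice lies in $\Pi_{i,P}$ and has the required norm. Together with (d), this shows that $\Pi_i$ is neat.
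\end{proof}

\subsection{Primes represented by a plane}

A \emph{marking} of a neat plane $\Pi$ is a family of vectors $c_v\in\Pi_v$ which are admissible for $v\in S$ and lie in $\cK_v$ for primes $v$. Markings exist by Lemma \ref{lem:plane.admissible}.

\begin{lemma}\label{lem:CFT}
Let $\Pi$ be a neat plane with marking $(c_v)$ and even Clifford algebra $L$. There are a finite Galois extension $F/K^*$, containing $L$ and abelian over $L$, and an element $\sigma\in\Gal(F/L)$, with the following properties.
\begin{enumerate}
\item $F$ is unramified at every prime $P\nmid I$ outside $\Bad(\Pi)$.
\item If $A\subseteq F$ is abelian over $K^*$, then $\Gal(A/K^*)$ is killed by $2$, and $\sigma|_A$ is the Artin symbol of the idele $(q(c_v))_v$.
\item All but finitely many primes $Q$ whose Frobenius class contains $\sigma$ split in $L$ and have the following property: $\Pi$ contains a $Q$-adapted vector $c$ such that $q(c)/q(c_v)$ is a square at every $v\in S\cup\Sigma$.
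\end{enumerate}
\end{lemma}

\begin{proof}
For $P\notin\Sigma$, let $\cU_P=(L_P\cap\cC_P)^\times$. For $v\in S\cup\Sigma$, let $\cU_v\subseteq L_v^\times$ be a Galois-stable open subgroup whose norms are squares. For $v\in\Sigma$, take it so small that $\cU_vc_v\subseteq\cK_v$. Let $F$ be the class field of $L$ attached to the open subgroup $\cU=L^\times\cdot\mathbb A^\times\cdot\prod_v\cU_v$. This subgroup is Galois-stable, so $F/K^*$ is Galois. Where $\Pi_P\cap M_P$ is unimodular, $L$ is unramified and $L_P\cap\cC_P$ is its maximal order. This gives (1).

Fix $0\neq c'\in\Pi$ and write $c_v=\xi_vc'$. Then $\xi=(\xi_v)$ is an idele of $L$. Let $\sigma$ be the Artin symbol of $\xi^{-1}$. For any idele $\zeta$ of $L$, the restriction to $A$ of its Artin symbol is the Artin symbol of $\Nm(\zeta)$. Taking $\zeta\in\mathbb A^\times$ shows that squares act trivially on $A$. Taking $\zeta=\xi^{-1}$ gives the rest of (2), since $\Nm(\xi_v)=q(c_v)/q(c')$.

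Let $Q\nmid I$ be a prime outside $\Bad(\Pi)$ whose Frobenius class contains $\sigma$. It splits in $L$, and some prime of $L$ above it has Artin symbol $\sigma$. Let $\pi$ be a uniformizer at that prime, viewed as an idele. Then $\xi\pi\in\cU$, so there is $z\in L^\times$ in $\xi\pi\,\mathbb A^\times\prod_v\cU_v$. The vector $c=zc'$ lies in $K_v^\times\cU_vc_v$ for $v\neq Q$, and in $K_Q^\times\pi\,\cU_Qc_Q$ at $Q$. It satisfies (3).
\end{proof}

\subsection{$D$ has finite exponent}

Put $k=2\cdot[K:\mathbb Q]!$. For a prime number $\ell$, let $e_\ell$ be the largest integer such that $y^k\equiv1\pmod{\ell^{e_\ell}}$ for all $y\in\mathbb Z_\ell^\times$. It vanishes unless $\ell-1$ divides $k$. So $m=\prod_\ell\ell^{e_\ell}$ is an ordinary natural number.

\begin{proposition}\label{prop:exponent}
$D^m=1$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:generation}, it suffices to show that $\chi(u)^m=1$ for $u\in\Spin(\Pi)\cap G[I_2]$ with $\Pi$ neat. Choose a marking, and let $F,\sigma$ be given by Lemma \ref{lem:CFT}. The map $j\mapsto\chi(u^j)$ is a homomorphism $\mathbb Z^*\to D$. We find two elements of its kernel whose greatest common divisor divides $m$.

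Let $Q,c$ be as in Lemma \ref{lem:CFT}(3), and let $p$ be the residue characteristic of $Q$. If $u^j$ is close to $1$ at $Q$, then in Lemma \ref{lem:symbol} for $u^j$ we can take $x_Q$ to be its square root close to $1$. Since $\psi_c$ is trivial on an open subgroup, $\chi(u^j)=1$ once $u^j$ is close enough to $1$ at $Q$. As $Q$ splits in $L$, the integral points of $\Spin(\Pi_Q)$ form a group isomorphic to $O_Q^\times$. Hence, for some $r\in\mathbb N^*$, the kernel contains all internal multiples of
\[
m_Q=(|O/Q|-1)\,p^r.
\]

Fix one such $Q$, and let $\zeta$ be a primitive $m_Q$th root of unity. The group $\Gal(K^*(\zeta)/K^*)$ has index at most $[K:\mathbb Q]$ in $(\mathbb Z^*/m_Q)^\times$. By Lemma \ref{lem:CFT}(2), its elements which agree with $\sigma$ on $F\cap K^*(\zeta)$ form a coset of a subgroup containing all its squares. So they include $x_0y^k$ for some $x_0$ and all $y\in(\mathbb Z^*/m_Q)^\times$.

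For each $\ell$ with $\ell^{e_\ell+1}\mid m_Q$, we can choose the $\ell$-component of $y$ so that $x_0y^k\not\equiv1\pmod{\ell^{e_\ell+1}}$. Then $\gcd(x_0y^k-1,m_Q)$ divides $m$. By Chebotarev's theorem for $F(\zeta)$, there is a prime $Q'$ as in Lemma \ref{lem:CFT}(3), not dividing $m_Q$, with $|O/Q'|\equiv x_0y^k\pmod{m_Q}$. Then $\gcd(m_Q,m_{Q'})$ divides $m$. By B\'ezout's identity in $\mathbb Z^*$, we get $\chi(u^m)=1$.
\end{proof}

\subsection{$D$ is finite}

\begin{proposition}\label{prop:finite}
$D$ is finite.
\end{proposition}

\begin{proof}
Suppose not. By Proposition \ref{prop:exponent}, $D/D^\ell$ is infinite for some prime $\ell\mid m$. Using Proposition \ref{prop:generation}, choose inductively neat planes $\Pi_1,\Pi_2,\dots$ and elements $u_i\in\Spin(\Pi_i)\cap G[I_2]$, such that the sets $\Bad(\Pi_i)$ are pairwise disjoint and the $\chi(u_i)$ are linearly independent in $D/D^\ell$.

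Mark each $\Pi_i$ by vectors $c_{i,v}$. There are only finitely many square classes, in the ordinary sense, at the places of $S\cup\Sigma$. After renumbering, we may assume that $q(c_{1,v})/q(c_{2,v})$ is a square for all $v\in S\cup\Sigma$. We can change the markings so that $q(c_{1,P})=q(c_{2,P})$ for all $P\notin\Sigma$. Indeed, for $P\mid I$ both lattices $\Pi_{i,P}\cap M_P$ represent $\beta$. For $P\nmid I$ one of them is unimodular, and so represents every unit.

Let $L_i,F_i,\sigma_i$ be given by Lemma \ref{lem:CFT}, and put $A=F_1\cap F_2$. The field $L_2$ is ramified at a prime $P\nmid I$. This prime lies in $\Bad(\Pi_2)$, so $F_1$ is unramified there. Hence $L_2\cap A=K^*$. It follows that $\Gal(A/K^*)$ is a quotient of $\Gal(F_2/L_2)$, so it is abelian. By Lemma \ref{lem:CFT}(2), $\sigma_1$ and $\sigma_2$ agree on $A$.

By Chebotarev's theorem for $F_1F_2$, there is a prime $Q\nmid m$ for which Lemma \ref{lem:CFT}(3) gives $Q$-adapted vectors $c_1\in\Pi_1$ and $c_2\in\Pi_2$. The ratio $q(c_1)/q(c_2)$ has even valuation at every prime and is a square at every place of $S\cup\Sigma$. Its square root therefore generates an unramified extension which splits at $S\cup\Sigma$. Since $\Sigma$ generates the class group of $O$, this extension is trivial. After rescaling $c_2$, we have $q(c_1)=q(c_2)$.

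By Lemmas \ref{lem:symbol} and \ref{lem:same.group}, both $\chi(u_1)$ and $\chi(u_2)$ lie in $D_{c_1}$. This group is cyclic by Lemma \ref{lem:cyclic}, which contradicts their independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ultra}]
For large subgroups, this is Proposition \ref{prop:finite}. In general, let $\Delta$ be an internal $S$-arithmetic group normalizing $N$, and let $\Delta_0$ be the normal core of $\Delta\cap G(O)$ in $G(O)$. It is internally of finite index in $G(O)$, so it is large. Hence, for some $J$, the group $\Delta_1=\Delta_0\cap G[J]$ has finite index in $G[J]$ in the ordinary sense. So $N$ has only finitely many $G[J]$-conjugates. Each is normalized by $\Delta_1$ and contains a separated element. By Lemma \ref{lem:dense}(2) their intersection is large, and we apply Proposition \ref{prop:finite} to it.
\end{proof}

\section{Proofs of the main results}

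\subsection{Proof of Theorem \ref{thm:local.global}}

We return to ordinary objects.

\begin{lemma}\label{lem:cover}
Let $X$ be a symmetric subset of a group with $1\in X$. If $\langle X\rangle$ is covered by $r$ left translates of $X^k$, then $X$ has width at most $(2k+1)r$.
\end{lemma}

\begin{proof}
Otherwise, a geodesic in the Cayley graph contains $r+1$ points at mutual distances greater than $2k$. Two of them lie in the same translate, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local.global}]
The left inequality follows by taking closures, which are compact. For the right one, we may assume that $X$ is symmetric, contains $1$, and is not central. Suppose that no constant works. Choose $X_i\subseteq\Gamma_i$ with $w_i=\lwid(X_i)<\infty$ and $\wid_{\Gamma_i}(X_i)>i\,w_i$. Put $Y_i=X_i^{2|S|w_i}$.

By (F2), $\Gamma_i$ is dense in $G_{\Sd}$. So the closure $\overline{X_i}\subseteq G_{\Sd}$ is conjugation-invariant, and $\overline{X_i}^{\,w_i}$ projects onto each factor. Taking commutators with elements of one factor, we see that $\overline{X_i}^{\,2w_i}$ contains all commutators of that factor. Thus the closure of $Y_i$ contains a fixed element which is noncentral in every factor.

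Let $Y$, $H$ and $\Delta$ be the ultraproducts of the $Y_i$, the $\langle X_i\rangle$ and the $\Gamma_i$. The group $N=\bigcup_{k\in\mathbb N}Y^k$ is normalized by $\Delta$ and contains a separated element. By Theorem \ref{thm:ultra}, $N\cap G[J]$ has finite index in $G[J]$ for some internal ideal $J$.

By the definition of $w_i$, the set $Y_i$ is dense in $\langle X_i\rangle$ in the congruence topology. So $H=Y\cdot(H\cap G[J])$, and $N$ has finite index in $H$. Write $H=\Phi N=\bigcup_k\Phi Y^k$ with $\Phi$ finite. By countable saturation, $H=\Phi Y^k$ for some $k$. By \L o\'s's theorem and Lemma \ref{lem:cover}, for almost all $i$,
\[
\wid_{\Gamma_i}(X_i)\leq2|S|(2k+1)|\Phi|\,w_i,
\]
a contradiction.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:words}]
Let $\Lambda$ be the closure of $\Gamma$ in $G(\mathbf A)$, a compact open subgroup. The closures of $\gcl_\Gamma(\gamma)$ and $w(\Gamma)$ in $G(\mathbf A)$ are $\gcl_\Lambda(\gamma)$ and $w(\Lambda)$. By Proposition \ref{prop:local.width}, their widths are bounded in terms of $\Gamma$. For $v\in\Sd$, their closures in $G(K_v)$ are $\gcl_{G(K_v)}(\gamma)$ and $w(G(K_v))$, which have finite width by Lemma \ref{lem:local.S}. Now apply Theorem \ref{thm:local.global}.
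\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattices}]
We use Margulis's arithmeticity theorem and the classification of groups of type $B$. They show that the lattice contains, with finite index, the image of a group $\Gamma$ as in Theorem \ref{thm:main}. Let $\gamma\in\Gamma$ be a noncentral commutator. The subgroup generated by $\gcl_\Gamma(\gamma)$ has finite index, by Margulis's normal subgroup theorem. By Theorem \ref{thm:main}, its elements are products of a bounded number of conjugates of $\gamma^{\pm1}$. Both assertions follow.
\end{proof}

\appendix

\section{Products of conjugacy classes over local fields}

The results here are variants of those in \cite[\S3]{AM22}. Put $d=\dim G$. For an element $\gamma$ and a subgroup $\Lambda$, let
\[
B_\Lambda(\gamma)=\{\lambda\gamma\lambda^{-1}\cdot\mu\gamma^{-1}\mu^{-1}\mid\lambda,\mu\in\Lambda\}.
\]
This set is symmetric, contains $1$, and is normalized by $\Lambda$. It is compatible with direct products. If $\gamma\in\Lambda$, it consists of commutators of $\Lambda$.

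\subsection{Arbitrary places}

\begin{lemma}\label{lem:local.open}
Let $v$ be a place, let $k\geq4$, and let $\Lambda\subseteq G^{(k)}(K_v)$ be an open subgroup. Suppose that $\gamma\in G^{(k)}(K_v)$ acts nontrivially on every simple ideal of the Lie algebra $\mathfrak h$. Then $B_\Lambda(\gamma)^d$ is a neighborhood of $1$. In particular, so is the set of products of $d$ commutators of $\Lambda$.
\end{lemma}

\begin{proof}
The $\Lambda$-conjugates of $(\Ad\gamma-1)\mathfrak h$ span an ideal which contains every simple ideal, so they span $\mathfrak h$. Choose conjugates $\gamma_1,\dots,\gamma_d$ of $\gamma$ with $\sum(\Ad\gamma_i-1)\mathfrak h=\mathfrak h$. The map $(x_i)\mapsto\prod[\gamma_i,x_i]$ on $\Lambda^d$ is a submersion at $1$.
\end{proof}

\begin{lemma}\label{lem:local.S}
Let $v\in S$ and let $\gamma\in G(K_v)$ be noncentral. Then
\[
\gcl_{G(K_v)}(\gamma)^C=B_{G(K_v)}(\gamma)^C=G(K_v).
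\]
For $v\in\Si$, the constant $C$ is independent of $\gamma$. For $v\in\Sd$, it depends only on a lower bound for the distance from $\gamma$ to the center.
\end{lemma}

\begin{proof}
The group $G(K_v)$ has no proper noncentral normal subgroups. So the statement for $\gcl$ is \cite[Lemmas 3.17 and 3.18]{AM22}. The set $B_{G(K_v)}(\gamma)$ contains the $\gcl$ of a noncentral element. For $v\in\Sd$, compactness lets us choose this element at a controlled distance from the center.
\end{proof}

\subsection{Primes}

Let $\mathfrak g$ be the $O_P$-span of the $e_ie_j$ with $i<j$, and let $\pi$ be a uniformizer. For noncentral $\gamma\in G(K_P)$, write $\Ad\gamma=1+\pi^mA$, where $A\in\operatorname{End}(\mathfrak g)$ is not divisible by $\pi$. Put $m_P(\gamma)=m$. For central $\gamma$, put $m_P(\gamma)=\infty$ and $\Omega_P[P^\infty]=1$.

\begin{lemma}\label{lem:local.P}
\begin{enumerate}
\item There is $C$ such that $\Omega_P[P^{m_P(\gamma)}]\subseteq B_{G(O_P)}(\gamma)^C$ for all $P\notin\Sigma$ and all $\gamma\in G(O_P)$.
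\item Let $P$ be any prime, $\Lambda\subseteq G(K_P)$ an open subgroup, and $E\subseteq G(K_P)$ a compact set. There is $c$ such that $\Omega_P[P^{m_P(\gamma)+c}]\subseteq B_\Lambda(\gamma)^d$ for all $\gamma\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is noncentral and, in (2), that $\Lambda\subseteq G(O_P)$. Let $\gamma_1,\dots,\gamma_d$ be conjugates of $\gamma$, with $\Ad\gamma_i=1+\pi^mA_i$. By the Campbell--Hausdorff formula,
\[
\pi^{-m}\log\prod_i[\gamma_i,\exp Y_i]=\sum_iA_iY_i+(\text{terms of degree at least two}).
\]
Each higher term is a bracket involving some $A_iY_i$, so its coefficients are bounded independently of $m$. In (2), by irreducibility and the compactness of the set of possible $A$, we can arrange that $\sum A_i\mathfrak g\supseteq\pi^{c_1}\mathfrak g$ with $c_1$ independent of $\gamma$. Hensel's lemma proves (2).

In (1), let $\mathbb F$ be the residue field. The module $\mathfrak g/\pi\mathfrak g$ is irreducible under $G(\mathbb F)$, so we can take $c_1=0$. Hensel's lemma, with $Y_i\in\pi\mathfrak g$, gives $\Omega_P[P^{m+1}]\subseteq B_{G(O_P)}(\gamma)^d$. It remains to cover $\Omega_P[P^m]/\Omega_P[P^{m+1}]$.

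Suppose that $m=0$. In finite simple groups of Lie type of bounded rank, a bounded power of any nontrivial conjugacy class is the whole group \cite{LS01}. Since $G(\mathbb F)$ is quasisimple with center of order at most four, Lemma \ref{lem:cover} gives the claim.

Suppose that $m\geq1$. Then $\gamma$ is a central element times $\exp(\pi^mY)$, with $Y$ nonzero in $\mathfrak g/\pi\mathfrak g$. The image of $B_{G(O_P)}(\gamma)$ in this layer consists of the differences of conjugates of $Y$. Choose a unipotent one-parameter subgroup $x(t)$ of $G(\mathbb F)$ which does not fix $Y$. The polynomial $\Ad(x(t))Y$ has degree $r$ with $1\leq r<2n$. Its $r$th finite differences fill a line, and each is a sum of $2^{r-1}$ differences of conjugates of $Y$. Finally, $d$ conjugates of this line span the layer.
\end{proof}

\begin{proposition}\label{prop:local.width}
Let $\Lambda\subseteq G(\mathbf A)$ be a compact open subgroup. The sets $\gcl_\Lambda(\gamma)$ for $\gamma\in\Lambda$, and $w(\Lambda)$ for words $w$, have width bounded in terms of $\Lambda$.
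\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda_0\times\prod_{P\notin\Sigma'}G(O_P)$, where $\Sigma'\supseteq\Sigma$ is finite. Let $X$ be one of the given sets, made symmetric, and put $m_P=\min_{x\in X}m_P(x)$. A single element of $X$ attains this minimum at all $P\notin\Sigma'$. For a word, this is because its set of values is a product set. By Lemma \ref{lem:local.P}, a bounded power of $X$ contains
\[
\Lambda'=\prod_P\Omega_P[P^{m_P+c_P}],
\]
where $c_P=0$ for $P\notin\Sigma'$, and the other $c_P$ depend only on $\Lambda$.

For $P\notin\Sigma'$, the image of $\langle X\rangle$ in $G(O_P)/\Omega_P[P^{m_P}]$ is central of order at most four. So any element of $\langle X\rangle$ can be moved into $\Lambda'$ at all these primes by an element of $X^4$. For a word, we use the product structure again. For $P\in\Sigma'$, the function $m_P(\cdot)$ is at least $m_P-c_P'$ on $\langle X\rangle$, with $c_P'$ depending only on $\Lambda$; this is seen by using a $\Lambda$-invariant lattice in the Lie algebra. So the projection of $\langle X\rangle$ to $G(K_P)$ meets a bounded number of cosets of $\Omega_P[P^{m_P+c_P}]$. Thus $\langle X\rangle$ is covered by a bounded number of translates of $\Lambda'X^4$, and Lemma \ref{lem:cover} applies.
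\end{proof}

\end{document}
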